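\documentclass[12pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem*{thma}{Theorem A}
\newtheorem*{thmb}{Theorem B}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\def\RR{\mathbb{R}}\def\CC{\mathbb{C}}\def\ZZ{\mathbb{Z}}\def\PP{\mathbb{P}}
\def\A{\mathcal{A}}\def\B{\mathcal{B}}\def\C{\mathcal{C}}\def\D{\mathcal{D}}
\def\G{\mathcal{G}}\def\Q{\mathcal{Q}}\def\Par{\mathcal{P}}
\def\vf{\varphi}\def\hf{\hat{\varphi}}\def\tf{\tilde{\varphi}}\def\ve{\varepsilon}
\def\hx{\hat{\mathsf{x}}}\def\hy{\hat{\mathsf{y}}}\def\ux{\underline{x}}
\def\fc{\mathfrak{c}}\def\fj{\mathfrak{j}}\def\dd{\mathsf{d}}\def\bg{\mathbf{g}}
\renewcommand{\Re}{\operatorname{Re}}\renewcommand{\Im}{\operatorname{Im}}

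\begin{document}

\title{Normal functions and quantum curves of genus one}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Doran, Kerr and Sinha Babu related the spectrum of a quantized mirror curve of genus one to the zeroes of a higher normal function. Their theorem concerns $\hbar=2\pi$, tempered polynomials, fifteen of the sixteen reflexive polygons, and a set of eigenvalues of density one. We remove these four restrictions. For every reflexive polygon, all real masses and every $\hbar>0$, the spectrum is simple, and the $n$th eigenvalue, for each $n\geq0$, is the unique point at which a deformation of the normal function equals $n+\frac12$. This is the exact quantization condition of Wang, Zhang and Huang, written in terms of the quantum periods of the curve.
\end{abstract}
\maketitle

\section{Introduction}\label{S1}

A reflexive polygon $\Delta$ determines a toric weak del Pezzo surface, whose canonical bundle is a Calabi-Yau threefold. Its mirror curves have genus one; they are the level sets of a Laurent polynomial $\vf$ with Newton polygon $\Delta$ and no constant term. Replacing each monomial $\ux^m$ by $e^{m_1\hx+m_2\hy}$, where $[\hx,\hy]=i\hbar$, turns $\vf$ into an operator $\hf$ on $L^2(\RR)$. For positive coefficients its spectrum is a discrete sequence $\lambda_0\leq\lambda_1\leq\cdots$ (see \cite{KM,LST}), which topological string theory predicts exactly \cite{GHM,CGM}.

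Doran, Kerr and Sinha Babu \cite{DKS} translated one case of this prediction into Hodge theory. Suppose that $\hbar=2\pi$ and that $\vf$ is \emph{tempered}, meaning that its edge polynomials are powers of $1+x$. On each smooth curve $\C_a$ compactifying $\vf+a=0$, the regulator of the $K_2$-symbol $\{-x_1,-x_2\}$ gives a point $\nu^K(a)$ of the Jacobian, and the prediction reads
\begin{equation}\label{e1.1}
\sigma(\hf)=\{a\mid \nu^K(a)\equiv0\text{ in }J(\C_a)\}.
\end{equation}
For $\Delta\subset\RR\times[-1,1]$, Theorem A of \cite{DKS} says that the right-hand side is contained in the spectrum and has density one there.

For other $\hbar$ and $\vf$, the expected substitute for \eqref{e1.1} is the condition $\nu=n+\frac12$ of Wang, Zhang and Huang \cite{WZH}, where
\begin{equation}\label{e1.2}
\nu(t)=\nu_0(t)+\tfrac1{2\pi}\bigl(\Pi(a)+\tilde\Pi(\tilde a)\bigr),\qquad t=t(a)=\tilde t(\tilde a).
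\end{equation}
Here $\nu_0$ is an explicit quadratic polynomial, $t(a)$ is the quantum mirror map, and $\Pi$ is the power series part of the quantum $B$-period. Tildes refer to the \emph{modular dual} operator $\tf$, whose Planck constant is $4\pi^2/\hbar$. All these are defined in \S\ref{S2}. The series $\Pi$ is an expansion at $a=\infty$, and its coefficients have poles at rational values of $\hbar/\pi$. So part of the problem is to show that \eqref{e1.2} has a meaning at every $\hbar$ and at the bottom of the spectrum.

We say that $\vf$ has \emph{real masses} if its coefficients are positive and its edge polynomials have only real roots. We call $\hbar$ \emph{Diophantine} if $\hbar/2\pi$ is neither rational nor a Liouville number.

\begin{thma}[Theorems \ref{tmain} and \ref{tsimple}]
Let $\Delta$ be any reflexive polygon, and let $\vf$ have real masses.
\begin{enumerate}
\item For Diophantine $\hbar$, \eqref{e1.2} converges for large $t$. Its sum continues analytically in $t$, and extends continuously to all $\hbar>0$, on a half-line $J$ containing every $t(\lambda_n)$.
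\item For every $\hbar>0$, the operators $\hf$ and $\tf$ have simple spectrum and the same $n$th eigenfunction, and $t(\lambda_n)=\tilde t(\tilde\lambda_n)$.
\item For every $\hbar>0$ and every $n\geq0$ we have $\nu(t(\lambda_n))=n+\frac12$. There are no other points of $J$ at which $\nu\in\ZZ+\frac12$.
\end{enumerate}
\end{thma}

The function $\nu$ deforms the higher normal function, and specializing Theorem A settles \eqref{e1.1}.

\begin{thmb}[Theorem \ref{tsusy}]
For $\hbar=2\pi$ and $\vf$ tempered, $\nu^K=\nu+\frac32$. Equality \eqref{e1.1} holds for all sixteen reflexive polygons, and $\nu^K(\lambda_n)=n+2$.
\end{thmb}

Besides \cite{DKS}, the closest earlier work is that of Sergeev \cite{Se}, Kashaev and Sergeev \cite{KS1,KS2}, and Babelon, Kozlowski and Pasquier \cite{BKP}. They solve certain second-order difference equations together with their modular duals, mainly for non-real $\hbar$. The idea of using both equations at once, which goes back to Faddeev \cite{Fa}, is basic here too. Rational $\hbar/2\pi$ was studied in \cite{HKT,Za}. The relation in part (2) was predicted in \cite{Ha,HKT}, and the cancellation of poles in part (1) is a mechanism discovered in \cite{HMO}. We know of no published proof of part (3) for real $\hbar\neq2\pi$.

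The proof begins in \S\ref{S3}, where a convexity argument shows that a certain Casorati determinant of an eigenfunction cannot vanish. This gives simplicity for all parameters. In \S\ref{S4} we take $\hbar$ Diophantine and build eigenfunctions by gluing local solutions attached to the edges of $\Delta$. We then express $(1+e^{2\pi i\nu})^{-1}$ through the resolvent of $\hf$, which continues it to all of $J$. By \S\ref{S3}, it has a pole at each eigenvalue, and none of these poles is lost when we pass to arbitrary $\hbar$ in \S\ref{S5}. An appendix fixes the numbering of the levels.

Like the theorems of \cite{DKS}, ours are statements about the curves alone. We do not prove the mirror symmetry identification of $\Pi$ with a derivative of the Nekrasov-Shatashvili free energy \cite{ACDKV}, nor the formula of \cite{GHM} for the spectral determinant. As for notation, $[\cdot]_0$ denotes a constant term, inner products are linear in the first slot, and $\psi^*(x):=\overline{\psi(\bar x)}$. The letters $C$ and $\ve$ stand for positive constants which may change from line to line.

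\section{A quantization condition and its ingredients}\label{S2}

\subsection{Quantum curves and their duals}\label{S2a}

Number the vertices $v_j$ of $\Delta$ cyclically in the clockwise direction, and write $v_{j+1}=v_j+\ell_ju_j$ with $u_j$ primitive and $\ell_j\geq1$. Put $m\wedge n=m_1n_2-m_2n_1$. Reflexivity means that $u_j\wedge v_j=1$, so $u_j=u_{j-1}-k_jv_j$ for integers $k_j\geq1$. The sums $r=\sum\ell_j$ and $r^\circ=\sum k_j$ count the boundary lattice points of $\Delta$ and of its polar polygon, and $r+r^\circ=12$.

A polynomial $\vf=\sum_{m\in\partial\Delta}a_m\ux^m$ has real masses exactly when its part supported on the $j$th edge has the form
\[
c_j\ux^{v_j}\prod_{\mu\in M_j}(1+e^{-\mu}\ux^{u_j}),\qquad c_j>0,
\]
for a multiset $M_j$ of $\ell_j$ real numbers. Then $c_{j+1}=c_j\exp(-\sum_{M_j}\mu)$. The space $\Par$ of such pairs $(\hbar,\vf)$ is connected, and the tempered polynomial is given by $c_j=1$, $\mu=0$. We set
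\[
\kappa=\frac{2\pi}{\hbar},\qquad q=e^{i\hbar},\qquad s=\pi+\frac\hbar2,\qquad \beta=\frac{\hbar^2+4\pi^2}{24},
\]
with the convention $q^{1/2}=e^{i\hbar/2}$.

Let $\hx=x$ and $\hy=-i\hbar\partial_x$. For $m\in\RR^2$ put $X^m=e^{m_1\hx+m_2\hy}$, so that
\[
(X^m\psi)(x)=e^{m_1(x-i\hbar m_2/2)}\psi(x-i\hbar m_2),\qquad X^mX^n=e^{i\hbar\, m\wedge n/2}X^{m+n}.
\]
Let $\tilde a_m$ be the coefficients obtained from the data $c_j^\kappa$, $\kappa\mu$. The two operators are
\[
\hf=\sum a_mX^m,\qquad\tf=\sum\tilde a_mX^{\kappa m}.
\]
For $z\in\RR^2$ we write $\vf[z]=\sum a_me^{m\cdot z}$ and $\tf[z]=\sum\tilde a_me^{\kappa m\cdot z}$. If $m,n\in\ZZ^2$, then $X^m$ commutes with $X^{\kappa n}$. In the variables $\kappa\hx,\kappa\hy$, the operator $\tf$ is of the same type as $\hf$, with Planck constant $4\pi^2/\hbar$. So every construction below has a dual, marked by a tilde, in which $e^x$ becomes $e^{\kappa x}$ and the periods $2\pi i$ and $i\hbar$ trade places.

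A function is \emph{rapidly decreasing} if it is $O(e^{-N|\Re x|})$ as $|\Re x|\to\infty$ for every $N$, locally uniformly in $\Im x$. Let $\G$ be the space of rapidly decreasing entire functions, with seminorms $|g|_N=\sup_{|\Im x|\leq N}e^{N|\Re x|}|g(x)|$. We take $\hf$ and $\tf$ to be the Friedrichs extensions from $\G$.

As in \cite{LST}, we use the coherent states
\[
\chi_z(x)=(\pi\hbar)^{-1/4}e^{iz_2x/\hbar-(x-z_1)^2/2\hbar}
\]
and the transform $\B\psi(z)=\langle\psi,\chi_z\rangle$. The following facts are standard Gaussian computations:
\begin{gather}
\psi=\int\B\psi(z)\chi_z\frac{dz}{2\pi\hbar},\qquad|\langle\chi_z,\chi_{z'}\rangle|=e^{-|z-z'|^2/4\hbar},\label{ecs1}\\
X^m\chi_z=(\text{phase})\cdot e^{m\cdot z+\hbar|m|^2/2}\chi_{z+\hbar m},\label{ecs2}\\
\|X^{m/2}\psi\|^2=e^{-\hbar|m|^2/4}\int e^{m\cdot z}|\B\psi(z)|^2\frac{dz}{2\pi\hbar}.\label{ecs3}
\end{gather}
Moreover $\psi\in\G$ if and only if $\B\psi$ decays faster than every exponential. Thus the form domain of $\hf$ is $\Q=\bigcap_{m\in\Delta}\operatorname{dom}X^{m/2}$, and it embeds compactly in $L^2$. If $\psi$ is a normalized eigenfunction with eigenvalue $\lambda$, Jensen's inequality gives
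\begin{equation}\label{ejensen}
\vf[z_\psi]<\lambda,\qquad z_\psi:=(\langle\hx\psi,\psi\rangle,\langle\hy\psi,\psi\rangle).
\end{equation}

\begin{lem}\label{lcont}
Each $\lambda_n$ is continuous on $\Par$. Along a convergent sequence in $\Par$, normalized $n$th eigenfunctions have a subsequence converging in $L^2$ to an eigenfunction for the limiting $\lambda_n$.
\end{lem}
\begin{proof}
After rescaling $x$ by $\sqrt\hbar$, the forms become $\sum a_m\|e^{\sqrt\hbar H_m/2}\psi\|^2$ with fixed self-adjoint operators $H_m$. They are continuous in the parameters on the core $\G$, and jointly lower semicontinuous by Fatou's lemma. Sets on which they are bounded are precompact, locally uniformly on $\Par$. Both claims follow from these facts and the min-max principle.
\end{proof}

By the Stone-von Neumann theorem we may use $(u_j,v_j)$ as the basis of $\ZZ^2$. We call the resulting realization the \emph{$j$th frame}. In it $X^{u_j}=e^x$, and $X^{v_j}$ is the shift $V\colon\psi(x)\mapsto\psi(x-i\hbar)$. The coordinates of $z$ are $z_1=u_j\cdot z$ and $z_2=v_j\cdot z$. The polygon lies between the heights $-w_j$ and $1$, for an integer $w_j\geq1$, and its top edge contributes the term $b_jV$ to $\hf$, where
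\[
b_j(x)=c_j\prod_{\mu\in M_j}(1+e^{x-i\hbar/2-\mu}).
\]
If $\Delta$ also has a horizontal bottom edge, then $w_j=1$, and the frame of that edge is obtained by $x\mapsto-x$ and multiplication by an imaginary Gaussian. The \emph{mass lines} of the frame are the lines $\Re x=\mu$ for $\mu\in M_j$, and the lines $\Re x=-\mu$ for the masses of the bottom edge, if there is one.

One passes from frame $j-1$ to frame $j$ by the unitary operator
\[
T_j=e^{ik_j\hy^2/2\hbar}\,e^{i\ell_{j-1}\hx^2/2\hbar},
\]
which preserves $\G$. Its factors lie on one-parameter subgroups of the metaplectic group \cite[Ch.~4]{Fo}. Following these once around $\Delta$ produces a loop of bases $(u,v)$ in which $v$ winds once about the origin. Such a loop generates $\pi_1(\mathrm{SL}_2(\RR))$, so the ordered product around $\Delta$ is
\begin{equation}\label{emaslov}
\textstyle\prod_jT_j=-1.
\end{equation}

Inspection of the sixteen reflexive polygons shows that each of the eleven which are not triangles has an edge with $w_j=1$. We number the edges so that
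\begin{equation}\label{eedge}
\text{either $\Delta$ is a triangle, or $w_1=1$.}
\end{equation}

\subsection{The quantum mirror map and Floquet solutions}\label{S2b}

For $z\in\RR^2$, let $\A_z$ be the Banach algebra of series $\sum_{m\in\ZZ^2}f_mX^m$ with norm $\sum|f_m|e^{m\cdot z}$. The constant term is a trace on it, and $\hf$ has norm $\vf[z]$. So the \emph{quantum mirror map}
\[
t(a)=\log a-\sum_{k>0}\frac{[\hf^k]_0}{ka^k}
\]
(cf.\ \cite{ACDKV,GRZZ}) converges for $|a|>\vf_{\min}:=\min\vf[z]$. We write $\tilde t$ for $\kappa^{-1}$ times the dual series, and put $F=a-\hf$, $\tilde F=\tilde a-\tf$.

Fix a frame, and drop its index. Elements of $\A_z$ are series $\sum e_k(x)V^k$ with $2\pi i$-periodic coefficients on the line $\Re x=z_1$, and $\sum\sup|e_k|e^{kz_2}$ is at most the norm. Superscripts on $\A_z$ will restrict the degree in $V$. The formal adjoint is $(eV^k)^\dagger=V^ke^*$. Let $S(a)$ be the vertical strip over the projection of the convex set $\{\vf[z]<|a|\}$ to the $z_1$-axis.

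\begin{lem}\label{lWH}
For $|a|>\vf_{\min}$ there are factorizations
\[
F=GL=L^\flat G^\flat,\qquad L=f-bV,\quad L^\flat=f^\flat-bV,
\]
where $G,G^\flat$ are polynomials of degree $w$ in $V^{-1}$ with constant coefficient $1$. All coefficients are $2\pi i$-periodic, holomorphic in $x\in S(a)$ and in $a$, and continuous on $\Par$. Furthermore:
\begin{enumerate}
\item[(a)] If $\vf[z]<|a|$, then $G,G^\flat$ are invertible in $\A_z^{\leq0}$ and $L,L^\flat$ are invertible in $\A_z^{\geq0}$. These elements and their inverses have norms bounded in terms of $|a|$ and $\vf[z]/|a|$.
\item[(b)] The functions $f,f^\flat$ have periodic logarithms with constant term $t(a)$.
\item[(c)] If $a>\vf_{\min}$, then $G^\flat=G^\dagger$ and $L^\flat=L^\dagger$. The coefficient $\Gamma(x)$ of $V^0$ in $F^{-1}\in\A_z$ satisfies $\Gamma^*=\Gamma$, $\Re\Gamma\geq1/2a$ and $[\Gamma]_0=t'(a)$.
\end{enumerate}
\end{lem}
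\begin{proof}
This is Wiener-Hopf factorization. Put $K=\hf/a$, of norm less than $1$, and solve $Z_-=1+(Z_-K)_{<0}$ and $Z_+=1+(KZ_+)_{\geq0}$ by iteration. The solutions are power series in $1/a$ whose terms do not depend on $z$. We have $Z_-(1-K)\in\A_z^{\geq0}$ and $(1-K)Z_+\in1+\A_z^{<0}$. Hence $Z_-(1-K)Z_+$ lies in both sets and equals $1$. So $G=(1-K)Z_+$ and $L=aZ_-(1-K)$ have one-sided inverses $Z_-$ and $Z_+/a$. These are two-sided for large $a$, and therefore for all $|a|>\vf[z]$ by analyticity. Comparing degrees in $L=Z_-F$ and $G=FL^{-1}$ gives the stated shapes. The other factorization is the mirror image of this one, and is its adjoint for real $a$.

The function $f/a$ is invertible and equals $1$ at $a=\infty$, so it has a periodic logarithm. Then (b) follows from
\[
t'(a)=[F^{-1}]_0=[G^{-1}\partial_aG]_0+[L^{-1}\partial_aL]_0=[\partial_a\log f]_0.
\]
Finally, $K$ acts as a strict contraction on the space of functions $\chi$ on $x+i\hbar\ZZ$ with $\chi e^{z_2\Im x/\hbar}\in\ell^2$. The number $a\Gamma(x)$ is a diagonal entry of $(1-K)^{-1}$ on that space, so its real part is at least $\frac12$.
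\end{proof}

In particular $t$ and $\tilde t$ are increasing on $(\vf_{\min},\infty)$ and $(\tf_{\min},\infty)$. Their inverses $a(t)$, $\tilde a(t)$ also extend holomorphically to a right half-plane. Define the open half-line
\[
J=\{t\in\RR\mid \vf[z]<a(t)\text{ and }\tf[z]<\tilde a(t)\text{ for some }z\in\RR^2\}.
\]

Next let $D(x)=\Phi_{\mathsf b}(x/2\pi\mathsf b)^{-1}$, where $\Phi_{\mathsf b}$ is Faddeev's quantum dilogarithm and $\mathsf b^2=\hbar/2\pi$. We recall its properties from \cite{Fa,KM}. It is meromorphic and tends to $1$ as $x\to-\infty$. Its poles, with multiplicity, are the points $-i(s+2\pi k+\hbar l)$ with $k,l\geq0$, and its zeroes are their negatives. It satisfies
\begin{gather}
D(x+\tfrac{i\hbar}2)=(1+e^x)D(x-\tfrac{i\hbar}2),\qquad D(x+i\pi)=(1+e^{\kappa x})D(x-i\pi),\label{eD1}\\
D(x)D(-x)=e^{-ix^2/2\hbar-i\beta/\hbar}.\label{eD2}
\end{gather}
Put $D_j(x)=\prod_{\mu\in M_j}D(x-\mu)$ and $\tau_j=t-\log c_j$. By \eqref{eD1}, $e^{i\tau_jx/\hbar}D_j$ is an eigenfunction of $b_jV$ and of its dual, with eigenvalues $e^t$ and $e^{\kappa t}$. This use of $D$ comes from \cite{KM}.

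For the rest of \S\ref{S2b}, and in the definitions of \S\ref{S2c}, let $\hbar$ be Diophantine. Then $|q^k-1|^{-1}$ and its dual grow at most polynomially in $k$. Writing $\log f=t(a)+\sum_{k\neq0}f_ke^{kx}$ in frame $j$, the function
\[
h_j(x)=\exp\sum_{k\neq0}\frac{f_ke^{kx}}{q^{-k}-1}
\]
is holomorphic on $S(a)$ and satisfies $h_j(x-i\hbar)=e^{-t}f(x)h_j(x)$. Define $h_j^\flat$ from $f^\flat$ in the same way. For $a=a(t)$ and $\tilde a=\tilde a(t)$, the \emph{Floquet solution}
\begin{equation}\label{eFloq}
\Psi_j=e^{i\tau_jx/\hbar}D_jh_j\tilde h_j
\end{equation}
is meromorphic on $S_j:=S(a)\cap\tilde S(\tilde a)$. Since $h_j$ has period $2\pi i$ and $\tilde h_j$ has period $i\hbar$, it is annihilated by $L$ and $\tilde L$, and so by $F$ and $\tilde F$.

\subsection{The quantum $B$-period}\label{S2c}

Following \cite{ACDKV}, the quantum $B$-period is the monodromy of the solution of $F\psi=0$ along the oval $\vf[z]=a$, computed as a series in $1/a$. We make this precise by comparing adjacent frames.

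For $\Re x<0$ we have $D=D_q\tilde D_q$, where
\[
D_q(x)=\exp\sum_{k>0}\frac{(-1)^{k-1}e^{kx}}{2ik\sin(k\hbar/2)};
\]
indeed the quotient has both periods and tends to $1$. On the parts of $S(a)$ to the left and to the right of $M_j$, respectively, put
\[
Y_j^-=h_j\prod_{\mu\in M_j}D_q(x-\mu),\qquad Y_j^+=h_j\prod_{\mu\in M_j}D_q(\mu-x)^{-1}.
\]
If $Y_{j-1}^+=\sum y_ne^{nx}$, set $Y_j^\sharp=\sum y_nq^{-k_jn^2/2}e^{nx}$. This converges on the same strip.

\begin{lem}\label{lC}
There is an $R$, independent of $\hbar$ and locally bounded in $\vf$, with the following property. For $|a|>R$, the strip $S(a)$ of frame $j$ contains $M_j$, and
\[
Y_j^\sharp(x)=C_j(a)\,Y_j^-(x-k_j\tau_j)
\]
on a strip $C<\Re x<k_j\log|a|-C$. The function $C_j$ is holomorphic and zero-free on $R<|a|\leq\infty$, and $C_j(\infty)=1$.
\end{lem}
\begin{proof}
Write $k=k_j$ and $\tau=\tau_j$. Use the coordinates $\xi=u_{j-1}\cdot z$ and $y=v_j\cdot z$, so that $u_j\cdot z=\xi-ky$. Every exponent $m\neq v_j$ of $\vf$ differs from $v_j$ by a nonzero, nonnegative combination of $u_j$ and $-u_{j-1}$. Put $y_0=\log|a/c_j|-1$. Then there is a $\xi_0>\max|\mu|$, depending only on $\vf$, such that $\vf[z]<|a|$ on the segment $y=y_0$, $\xi_0\leq\xi\leq ky_0-\xi_0$. For large $|a|$ we have $y_0<\Re\tau<y_0+2$. So both sides of the asserted identity are defined for $\xi_0+2k<\Re x<ky_0-\xi_0$, and each $S(a)$ contains its masses.

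In the basis $(u_{j-1},v_j)$, the function $e^{i\tau x/\hbar}Y_{j-1}^+$ is annihilated by $F$, by \eqref{eD2}. Apply $e^{ik\hy^2/2\hbar}$ to each term of its Fourier series. This shows that $e^{i\tau x/\hbar}Y_j^\sharp(x+k\tau)$ is annihilated by $F$ in frame $j$. On the line $\Re x=z_1$, the algebra $\A_{(z_1,\Re\tau)}$ acts on products of $e^{i\tau x/\hbar}$ with absolutely convergent Fourier series. It contains $G^{-1}$, because $\Re\tau>y_0$. Our function is therefore annihilated by $L$, as is $e^{i\tau x/\hbar}Y_j^-$. Their quotient has periods $2\pi i$ and $i\hbar$, so it is a nonzero constant $C_j(a)$.

Now fix a line $\Re x=\xi$ with $\xi$ large, and let $a\to\infty$. Then $Y_j^\sharp$ tends to a series $1+O(e^{-x})$. Since $[\log Y_j^-]_0=0$, we get $\log C_j=[\log Y_j^\sharp]_0\to0$.
\end{proof}

\begin{defn}
Put $\Pi(a)=-i\sum_j\log C_j(a)$, a power series in $1/a$ without constant term. The \emph{quantum normal function} is
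\begin{equation}\label{enu}
\nu(t)=\nu_0(t)+\frac{\Pi(a(t))+\tilde\Pi(\tilde a(t))}{2\pi},
\end{equation}
where, with $\mu$ running over all $r$ masses,
\[
\nu_0(t)=\frac1{2\pi\hbar}\Bigl(\frac12\sum_jk_j(t-\log c_j)^2-\frac12\sum_\mu\mu^2-r\beta\Bigr).
\]
\end{defn}

By Lemma \ref{lC}, $\nu$ is holomorphic on a half-plane $\Re t>T$. We take $T>0$ large, so that $(T,\infty)\subset J$ and the strips of the lemma and of its dual overlap. This can be done locally uniformly on all of $\Par$, and uniformly in $\hbar\leq2\pi$ for tempered $\vf$.

\begin{example}
For $\vf=x_1+x_2+x_1^{-1}x_2^{-1}$ all $k_j$ equal $3$. To leading order $y_{-1}=-(2i\sin\frac\hbar2)^{-1}$ and $y_1=q^{3/2}a^{-3}(2i\sin\frac\hbar2)^{-1}$, and $\log C_j=(1-q^{-3})y_1y_{-1}+\cdots$. Hence
\[
2\pi\hbar\,\nu_0=\frac{9t^2}2-\frac{\pi^2}2-\frac{\hbar^2}8,\qquad\Pi=\frac{3\sin(3\hbar/2)}{2\sin^2(\hbar/2)}\,a^{-3}+\cdots,
\]
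in agreement with \cite[(3) and (6)]{WZH}.
\end{example}

\begin{thm}\label{tmain}
There is a unique jointly continuous family of real-analytic functions $\nu\colon J\to\RR$, indexed by $(\hbar,\vf)\in\Par$, which is given by \eqref{enu} for Diophantine $\hbar$ and large $t$. At every point of $\Par$ and for every $n\geq0$, the operators $\hf$ and $\tf$ have the same $n$th eigenfunction, and
\[
t_n:=t(\lambda_n)=\tilde t(\tilde\lambda_n)\in J,\qquad\nu(t_n)=n+\tfrac12.
\]
The $t_n$ are the only points of $J$ at which $\nu\in\ZZ+\frac12$.
\end{thm}

\section{From eigenfunctions to Casorati determinants}\label{S3}

In this section $(\hbar,\vf)\in\Par$ is arbitrary.

\subsection{Regularity}\label{S3a}

Let $\D_j\subset L^2(\RR)$ consist of the vectors which, in frame $j$, are rapidly decreasing meromorphic functions on $\CC$ with polar divisor at most that of $D_j$. Put $\D=\sum_j\D_j$. This space is unchanged by duality. It plays the role of the Schwartz spaces of \cite{FG}.

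An element of $\D_j$ is holomorphic for $\Im x>-s$ in frame $j$. Therefore
\begin{equation}\label{edom}
\D_j\subset\operatorname{dom}X^m\qquad\text{whenever }u_j\wedge m<s/\hbar=\tfrac{1+\kappa}2.
\end{equation}

\begin{lem}\label{lD}
The operators $\hf$ and $\tf$ are defined on each $\D_j$, preserve it, and commute on it. In frame $j$, elements of $\D$ are meromorphic functions of at most exponential growth in horizontal strips, and the operators act on them by the pointwise formulas. Their poles in the lower half-plane come only from $\D_j$, and their other poles come only from a horizontal bottom edge.
\end{lem}
\begin{proof}
Let $p\in\D_j$. Since $b_j(x+i\hbar)D_j(x)=c_jD_j(x+i\hbar)$,
\begin{equation}\label{ecancel}
\text{the poles of $b_j(x+i\hbar)p(x)$ are at most those of $D_j(x+i\hbar)$.}
\end{equation}
So $b_jV$ preserves $\D_j$, as do $V^{-1}$ and $e^{\pm x}$. Also by \eqref{ecancel}, shifting contours gives $\langle p,\hf g\rangle=\langle\hf p,g\rangle$ for $g\in\G$, with $\hf p$ computed pointwise. As $p\in\Q$ by \eqref{edom}, $p$ lies in the domain of $\hf$. The dual argument applies to $\tf$, and the pointwise formulas commute.

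If the edge $l$ is not horizontal in frame $j$, then multiplication by an imaginary Gaussian conjugates $X^{u_l}$ to a nonzero power of $V$. By \eqref{edom}, an element of $\D_l$ lies in the domain of all real powers of $X^{u_l}$. So it is an imaginary Gaussian times an entire function bounded on horizontal strips. The frame of a bottom edge was described in \S\ref{S2a}.
\end{proof}

\begin{lem}\label{lreg}
Let $a\in\CC$, $p\in L^2$ and $g\in\G$, and suppose that $Fp=g$ when tested against $\G$. If $p\in\Q$, or if $\hbar=2\pi$, then $p\in\D$. If $p\in\Q$, then in any frame, on any compact set missing the mass lines,
\begin{equation}\label{ereg}
|p(x)|\leq C(\|p\|+|g|_N),
\end{equation}
where $C$ and $N$ are locally uniform in $a$ and on $\Par$.
\end{lem}
\begin{proof}
Test the equation against $\chi_z$ and use \eqref{ecs2}. On a closed subcone of the open normal cone of a vertex $v$, the term $e^{v\cdot z}$ dominates, so
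\[
|\B p(z+\hbar v)|\leq Ce^{-\ve|z|}\bigl(\textstyle\max_{m\in\Delta\cap\ZZ^2}|\B p(z+\hbar m)|+|\B g(z)|\bigr).
\]
The function $\B p$ is bounded. By iteration it decays faster than every exponential outside any conic neighborhood of the outer normals to the edges.

Restrict the integral in \eqref{ecs1} to disjoint narrow sectors about these normals. This writes $p$ as $\sum p_j$ plus an element of $\G$. The transform of $Fp_j$ decays faster than every exponential away from the $j$th normal. It also does so near that normal, because $Fp_j\equiv-\sum_{l\neq j}Fp_l$ modulo $\G$. Hence $g_j:=Fp_j\in\G$.

In frame $j$ the normal is the positive $z_2$-axis, and
\[
|\chi_z(x)|\leq Ce^{-\ve(\Re x-z_1)^2-z_2\Im x/\hbar}
\]
for bounded $\Im x$. So $p_j$ is holomorphic and rapidly decreasing for $\Im x>0$. If $p\in\Q$, then $e^{z_2/2}\B p\in L^2$, and the same is true for $\Im x>-\hbar/2$. By shifting contours, $Fp_j=g_j$ holds pointwise for $\Im x>\hbar$. We write this as
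\[
b_j(x+i\hbar)p_j(x)=-g_j(x+i\hbar)+\sum_{k=1}^{w_j+1}e_k(x)p_j(x+i\hbar k),
\]
where the $e_k$ are Laurent polynomials in $e^x$. It continues $p_j$ downwards to a rapidly decreasing meromorphic function on $\CC$.

If $p\in\Q$, poles occur only in $\Im x\leq-\hbar/2$, where $D_j(x+i\hbar)$ has no zeroes. Downward induction, using $b_j(x+i\hbar)D_j(x)=c_jD_j(x+i\hbar)$, then bounds the poles of $p_j$ by those of $D_j$. If $\hbar=2\pi$, the same induction works throughout $\Im x<0$. There are no real poles in that case, since $p_j$ and $V^{-1}p_j$ lie in $L^2$, which puts $p_j$ in the Hardy space of $0<\Im x<\hbar$.

Each step bounds its result by the form norm of $p$ and a seminorm of $g$, locally uniformly in the parameters. So does the change of frame in Lemma \ref{lD}. The square of the form norm is $a\|p\|^2-\langle g,p\rangle$, and \eqref{ereg} follows.
\end{proof}

\subsection{Simplicity of the spectrum}\label{S3b}

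We now work in frame $1$, chosen as in \eqref{eedge}, and put $w=w_1$. For $\psi\in\D$ define $W_0=1$ and
\[
W_d(x)=\det\bigl(\psi(x+i\hbar k+2\pi il)\bigr)_{0\leq k,l<d}.
\]
If $\psi$ satisfies, on some vertical strip, a nontrivial difference equation of order less than $d$ with step $i\hbar$ and $2\pi i$-periodic coefficients, then $W_d\equiv0$.

\begin{prop}\label{pcas}
Let $0\neq\psi\in\D$. Then $W_{w+1}\not\equiv0$. If $W_{w+2}\equiv0$, then $W_{w+1}$ does not vanish off the mass lines on the line $\Im x=\eta_0$, where $\eta_0=0$ for triangles and $\eta_0=-s$ otherwise.
\end{prop}
\begin{proof}
Suppose that $W_{d+1}\equiv0$ for some $d\leq w+1$, and take $d\geq1$ minimal. We must show that $d=w+1$ and locate the zeroes. Put $W=W_d$, except that $W(x)=W_2(x-is)$ if $d=2$ and $\Delta$ is not a triangle. The Desnanot-Jacobi identity
\[
W_{d+1}(x)W_{d-1}(x+2is)=W_d(x)W_d(x+2is)-W_d(x+i\hbar)W_d(x+2\pi i)
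\]
gives, with $s'=\pi-\hbar/2$,
\begin{equation}\label{eDJ}
W(x+is)W(x-is)=W(x+is')W(x-is').
\end{equation}

Let $\rho$ be the convolution of the indicator functions of $[-\pi,\pi]$ and $[-\frac\hbar2,\frac\hbar2]$. It is even, is positive exactly on $(-s,s)$, has integral $2\pi\hbar$, and satisfies $\rho''=\delta_s+\delta_{-s}-\delta_{s'}-\delta_{-s'}$. For real $\xi$ put
\[
H(\xi)=\int\rho(\eta)\log|W(\xi+i\eta)|\,d\eta.
\]
The Laplacian of $\log|W|$ is $2\pi$ times the divisor of $W$. Integrate by parts in $\eta$; the term containing $\rho''$ vanishes by \eqref{eDJ}. Thus $H''=2\pi\sum_x\operatorname{ord}_x(W)\rho(\Im x)\delta_{\Re x}$. Only finitely many terms are negative, so
\begin{equation}\label{eslope}
2\pi\sum_x\operatorname{ord}_x(W)\rho(\Im x)=H'(+\infty)-H'(-\infty).
\end{equation}

To bound the right-hand side, consider the inequalities $u_j\wedge m<s/\hbar$ for the non-horizontal edges. With $\eta=-\hbar m_2$ they read $A_-(\eta)<m_1<A_+(\eta)$, where $A_+$ is concave and $A_-$ is convex on $\RR$. For $-s\leq\eta\leq ws$, the difference $A=A_+-A_-$ is the length of a horizontal section of $\frac s\hbar\Delta$. Apply \eqref{edom} and the mean value inequality to each component of $\psi$. The components belonging to horizontal edges are rapidly decreasing, and we obtain
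\begin{equation}\label{edecay}
\log|\psi(\xi+i\eta)|\leq-A_\pm(\eta)\,\xi+o(|\xi|)\qquad(\xi\to\pm\infty),
\end{equation}
uniformly for bounded $\eta$.

Suppose first that $\Delta$ is a triangle. Then $A_\pm$ are affine, and $A(\eta)=c(ws-\eta)$ with $c>0$. In each term of the determinant the $d$ imaginary shifts have average $(d-1)s$. So the right-hand side of \eqref{eslope} is at most
\[
-d\int\rho(\eta)A(\eta+(d-1)s)\,d\eta=-2\pi\hbar\,c\,d\,s\,(w+1-d).
\]
The left-hand side is nonnegative, since $W$ is holomorphic for $\Im x>-s$. Hence $d=w+1$, and $W$ has no zeroes in $|\Im x|<s$.

Now suppose that $\Delta$ is not a triangle, so $w=1$. If $d=1$, then $W=\psi$ is holomorphic in $|\Im x|<s$, while $A>0$ on $(-s,s)$. This contradicts \eqref{eslope}. So $d=2$ and
\[
W(x)=\psi(x-is)\psi(x+is)-\psi(x-is')\psi(x+is').
\]
By concavity of $A_+$ and convexity of $A_-$, both products obey \eqref{edecay} with $A_\pm(\eta-s)+A_\pm(\eta+s)$ in place of $A_\pm(\eta)$. Let $\ell$ be the total lattice length of the horizontal edges. The functions $A_\pm$ are affine on either side of $0$. So $A(\eta-s)+A(\eta+s)$ is affine on $(-s,s)$, and its value at $0$ is $\ell s/\hbar$. The right-hand side of \eqref{eslope} is therefore at most $-2\pi s\ell$.

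Put $\delta=\min(\hbar,2\pi)$. The poles of $W$ in $|\Im x|<s$, counted with multiplicity, are among the points $\mu-i\delta n$ for top masses and $-\mu+i\delta n$ for bottom masses, with $n\geq0$. We have $\rho(0)=\delta$ and $\sum_{n\in\ZZ}\rho(\delta n)=\max(\hbar,2\pi)$, so $\sum_{n\geq0}\rho(\delta n)=s$. Thus the poles contribute at least $-2\pi s\ell$ to the left-hand side of \eqref{eslope}. This leaves no room for a zero in $|\Im x|<s$ off the mass lines.
\end{proof}

\begin{thm}\label{tsimple}
The spectra of $\hf$ and $\tf$ are simple, and the two operators have the same eigenfunctions, which lie in $\D$. If $\psi\neq0$ and $\hf\psi=a\psi$, then $G^\flat\psi\not\equiv0$ in frame $1$.
\end{thm}
\begin{proof}
Eigenfunctions of $\hf$ lie in $\D$ by Lemma \ref{lreg}, and they satisfy an equation of order $w+1$, so $W_{w+2}\equiv0$. Fix $x$ off the mass lines with $\Im x=\eta_0$. By Proposition \ref{pcas}, $\psi\mapsto W_{w+1}(x)$ is a homogeneous polynomial on each eigenspace which vanishes only at the origin. Over $\CC$ this forces dimension one. The same applies to $\tf$, and by Lemma \ref{lD} each operator preserves the eigenspaces of the other. Finally, $G^\flat\psi=0$ is an equation of order $w$, and would imply $W_{w+1}\equiv0$.
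\end{proof}

\section{The spectrum for Diophantine Planck constants}\label{S4}

Throughout this section $\hbar$ is Diophantine, and $E=e^{2\pi i\nu}$. Unless stated otherwise, $a=a(t)$ and $\tilde a=\tilde a(t)$.

\subsection{Construction of eigenfunctions}\label{S4a}

A Floquet solution lives on a vertical strip, so the operators $T_j$ cannot be applied to it. We first replace it by a pair of elements of $\G$.

Let $\Psi$ be holomorphic on a vertical strip, of at most exponential growth on closed substrips, and annihilated by $F$ and $\tilde F$. A \emph{splitting} is a decomposition $\Psi=\Psi^R-\Psi^L$ in which $\Psi^R$ extends holomorphically to the right and is rapidly decreasing as $\Re x\to+\infty$, and $\Psi^L$ does the same to the left. One splitting is given by
\begin{equation}\label{eCauchy}
\frac1{2\pi i}\int\Psi(\xi)e^{\xi^2-x^2}\frac{d\xi}{x-\xi},
\end{equation}
taken upwards along a vertical line to the left of $x$ for $\Psi^R$, and to the right of $x$ for $\Psi^L$. Two splittings differ by an element of $\G$. Write $\dd p=(Fp,\tilde Fp)$. Then $\dd\Psi^R=\dd\Psi^L$ on the strip, so together they define a \emph{cocycle} $\bg\in\G^2$. Its class $[\Psi]\in\G^2/\dd\G$ depends only on $\Psi$.

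This construction clearly commutes with multiplication by $e^{i\ell x^2/2\hbar}$. It is also compatible with the other factor of $T_j$.

\begin{lem}\label{lFourier}
Suppose that $\Psi=\sum_\eta n_\eta e^{i\eta x/\hbar}$ converges absolutely on its strip, with $\eta$ running over a countable subset of a vertical line. Let $U=e^{ik\hy^2/2\hbar}$ with $k\in\RR$. Then $\Psi_U=\sum n_\eta e^{ik\eta^2/2\hbar}e^{i\eta x/\hbar}$ converges on a translated strip and is annihilated by $UFU^{-1}$ and $U\tilde FU^{-1}$. Moreover $[\Psi_U]=U[\Psi]$.
\end{lem}
\begin{proof}
We have $X^me^{i\eta x/\hbar}=e^{m_2(\eta-i\hbar m_1/2)}e^{i\eta'x/\hbar}$ with $\eta'=\eta-i\hbar m_1$. The coefficients of such a series are unique, so $\dd\Psi=0$ is a system of finite linear relations among the $n_\eta$. This gives the first claim.

For a Gaussian $\gamma(y)=e^{-cy^2}$ with $\Re c>0$, put
\[
e_\eta^{R}(x),\;e_\eta^{L}(x)=\frac{-1}{2\pi i}\int e^{iyx/\hbar}\,\frac{\gamma(y)}{\gamma(\eta)}\,\frac{dy}{y-\eta},
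\]
integrating along a horizontal line above, respectively below, $\eta$. Then $e^R_\eta-e^L_\eta=e^{i\eta x/\hbar}$, and $|\gamma(\eta)|^{-1}\leq Ce^{-\ve|\eta|^2}$ on our vertical line. Given $N$, move the contour for $e^R_\eta$ to height $N$ or $N+2$, whichever is farther from $\eta$. The integral is then $O(e^{-\ve|\eta|^2-N\Re x/\hbar})$ for $\Re x$ bounded below. The residue $e^{i\eta x/\hbar}$ appears only if $\Im\eta>N$, and these residues sum to $O(e^{-N\Re x/\hbar})$ to the right of any line in the strip. Treating $e^L_\eta$ likewise, we find that $\Psi^R=\sum n_\eta e^R_\eta$ and $\Psi^L=\sum n_\eta e^L_\eta$ form a splitting.

Now consider
\[
g_{m,\eta}=X^me^R_\eta-e^{m_2(\eta-i\hbar m_1/2)}e^R_{\eta'}.
\]
The poles of the two Fourier integrands cancel. So $g_{m,\eta}\in\G$, with every seminorm $O(e^{-\ve|\eta|^2})$. If $F=\sum F_mX^m$, the relations among the $n_\eta$ give $F\Psi^R=\sum_{m,\eta}F_mn_\eta g_{m,\eta}$, and similarly for $\tilde F$. The operator $U$ multiplies Fourier integrands by $e^{iky^2/2\hbar}$. Hence $Ug_{m,\eta}$ is $e^{ik\eta^2/2\hbar}$ times the corresponding function formed with $UX^mU^{-1}$ and the Gaussian $\gamma(y)e^{iky^2/2\hbar}$. Summing proves the lemma.
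\end{proof}

Let $\Sigma\subset S_j$ be a substrip missing the mass lines. A splitting of $\Psi_j|_\Sigma$ extends meromorphically across $S_j$, by $\Psi^R=\Psi_j+\Psi^L$. The splittings on two such substrips differ by an element of $\D_j$.

\begin{prop}\label{pglue}
Let $\Re t>T$, and let $\bg$ be the cocycle of a splitting of $\Psi_1$ on such a substrip. There is a $p\in\D$ such that
\[
(1+E)\bg=\dd p,
\]
and $(1+E)\Psi^R-p-\Psi_1$ has no poles in the lower half of $S_1$.
\end{prop}
\begin{proof}
Let $\bg_j^-$ and $\bg_j^+$ be cocycles of $\Psi_j$ to the left and to the right of $M_j$. Then $\bg_j^--\bg_j^+=\dd p_j$, where $p_j\in\D_j$ and $p_j+\Psi_j$ is holomorphic on $S_j$.

To the left of $M_j$ we have $\Psi_j=e^{i\tau_jx/\hbar}Y_j^-\tilde Y_j^-$. To the right of $M_{j-1}$, \eqref{eD2} gives
\[
e^{i\ell_{j-1}x^2/2\hbar}\Psi_{j-1}=\theta_j\,e^{i\tau_jx/\hbar}Y_{j-1}^+\tilde Y_{j-1}^+,\qquad\theta_j=\prod_{\mu\in M_{j-1}}e^{-i(\mu^2/2+\beta)/\hbar}.
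\]
This is a series as in Lemma \ref{lFourier}, with $\eta=\tau_j-i\hbar n-2\pi il$ for $n,l\in\ZZ$. Since $e^{-2\pi ik_jnl}=1$, the multiplier factors as
\[
e^{ik_j\eta^2/2\hbar}=e^{ik_j\tau_j^2/2\hbar}\cdot q^{-k_jn^2/2}e^{nk_j\tau_j}\cdot\tilde q^{-k_jl^2/2}e^{\kappa lk_j\tau_j}.
\]
Lemmas \ref{lC} and \ref{lFourier} therefore give
\[
T_j\bg_{j-1}^+\equiv\gamma_j\bg_j^-\pmod{\dd\G},\qquad\gamma_j=\theta_je^{ik_j\tau_j^2/2\hbar}C_j\tilde C_j.
\]
By \eqref{enu}, $\prod\gamma_j=E$. Going once around $\Delta$ and using \eqref{emaslov}, we obtain $\bg_1^-=\dd p-E\bg_1^-$, where $p-p_1\in\sum_{j\neq1}\D_j$. By Lemma \ref{lD} this proves the claim for the left substrip. If $\Psi^R$ is changed by $p'\in\D_1$, we change $p$ by $(1+E)p'$.
\end{proof}

If $E(t)=-1$, then $p$ is annihilated by $F$ and $\tilde F$, and it is nonzero because it has poles. So $a(t)$ and $\tilde a(t)$ are eigenvalues. They are then positive, whence $\Im t\in2\pi\ZZ\cap\hbar\ZZ=\{0\}$. We have shown that
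\begin{equation}\label{ereal}
\Re t>T\text{ and }\nu(t)\in\ZZ+\tfrac12\quad\Longrightarrow\quad t\in\RR\text{ and }a(t)\in\sigma(\hf).
\end{equation}

We shall use the following consequence of the Blaschke condition several times:
\begin{equation}\label{eBl}
\parbox{0.8\textwidth}{\emph{a holomorphic function of polynomial growth on a right half-plane, which vanishes at distinct real points $t_n\sim C\sqrt n$, is zero.}}
\end{equation}
By Rouch\'e's theorem, $\nu=n+\frac12$ has a solution near the positive solution of $\nu_0=n+\frac12$ for each large $n$. These solutions are real by \eqref{ereal}. Applying \eqref{eBl} to $\nu-\nu^*$ shows that $\nu$ is real on $(T,\infty)$.

\subsection{Continuation to the bottom of the spectrum}\label{S4b}

We work in frame $1$ and omit the index. Suppose that $\vf[z]<|a|$ and $\tf[z]<|\tilde a|$. After moving $z$ slightly, we can choose a thin closed vertical strip $\Sigma$ about $\Re x=z_1$ which misses the mass lines, such that both inequalities hold at $(\Re x,z_2)$ for all $x\in\Sigma$. Call such a strip \emph{admissible}. A strip admissible for some $t\in J$ is admissible for all larger $t$, and also for nearby complex $t$ and nearby points of $\Par$. Put
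\[
\|\chi\|_\Sigma=\sup\{|\chi(x)|e^{z_2\Im x/\hbar}\mid x\in\Sigma,\ \Im x\geq0\}.
\]
Lemma \ref{lWH}(a) has two consequences, with constants locally uniform on $\Par$:
\begin{enumerate}
\item[(N1)] The operators $G^\flat$, $\tilde G$ and their inverses are bounded in this norm.
\item[(N2)] If $\chi$ is holomorphic on $\Sigma$ and is annihilated by $L$ or by $L^\flat$, then $\|\chi\|_\Sigma\leq C\sup\{|\chi(x)|\mid x\in\Sigma,\ 0\leq\Im x\leq\hbar\}$.
\end{enumerate}
For (N2), note that $\chi=(f^{-1}bV)^k\chi$, and that $(f^{-1}bV)^k$ is the term of degree $k$ in $L^{-1}f$. So its coefficient is $O(e^{-kz_2})$.

\begin{prop}\label{pcont}
The function $\fc=(1+E)^{-1}$ continues meromorphically to a neighborhood of $J$. Let $\Sigma$ be admissible, let $\Psi=\Psi^R-\Psi^L$ be a splitting on it, and put $g=F\Psi^R\in\G$. Then
\begin{equation}\label{ec}
G^\flat\bigl(\Psi^R-(a-\hf)^{-1}g\bigr)=\fc(t)\,G^\flat\Psi\qquad\text{on }\Sigma.
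\end{equation}
On a complex neighborhood of any compact interval in $J$,
\begin{equation}\label{ecbound}
|\fc(t)|\leq C\bigl(1+\operatorname{dist}(a(t),\sigma(\hf))^{-1}\bigr).
\end{equation}
Given any point of $\Par$ and a compact interval in its $J$, the same neighborhood and the same $C$ serve for all nearby Diophantine parameters.
\end{prop}
\begin{proof}
Write $\psi^R=\Psi^R-(a-\hf)^{-1}g$; it does not depend on the splitting. First let $t>T$ and $a\notin\sigma(\hf)$. Then $E\neq-1$ by \eqref{ereal}, and Proposition \ref{pglue} shows that $\psi^R-\fc\Psi$ has no poles in the lower half of $S_1$. So $\zeta=G^\flat(\psi^R-\fc\Psi)$ satisfies $L^\flat\zeta=0$ and has no poles with $\Im x<-w\hbar$. Divide $\zeta$ by the solution $e^{i\tau x/\hbar}D_1h^\flat$ of the same equation. The quotient is meromorphic and $i\hbar$-periodic, and for $\mu\in M_1$ it vanishes at $\mu-i(s+2\pi k)$ for all large $k$. These points accumulate modulo $i\hbar$. Hence $\zeta=0$, which is \eqref{ec}.

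Now fix $\Sigma$, and let $t$ vary in a connected neighborhood of a half-line on which $\Sigma$ is admissible. Use the splitting \eqref{eCauchy} along the two sides of $\Sigma$. Then $g$ is holomorphic in $t$ with values in $\G$. The resolvent is meromorphic with values in $L^2$, and by \eqref{ereg} the values of $\psi^R$ on $\Sigma$ are meromorphic in $t$ as well. By (N1) and (N2), $G^\flat\Psi\not\equiv0$ for each $t$. The quotient $G^\flat\psi^R/G^\flat\Psi$ is independent of $x$ for $t>T$, hence for all $t$, and it provides the continuation.

The size of $\Psi$ depends on small denominators, but it cancels from the estimate. The equation $L\Psi=0$ gives $|\Psi(x)|\leq Ce^{C|\Im x|}\|\Psi\|_\Sigma$ on $\Sigma$. By \eqref{eCauchy}, this bounds $\Psi^R$ to the right of the middle line of $\Sigma$, and $\Psi^L$ to its left. So $|g|_N$ and the values of $\Psi^R$ on compact subsets of $\Sigma$ are $O(\|\Psi\|_\Sigma)$. Now apply (N1), then (N2) to $G^\flat\psi^R$, and then \eqref{ereg}:
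\[
|\fc|\,\|\Psi\|_\Sigma\leq C\|G^\flat\psi^R\|_\Sigma\leq C\bigl(1+\operatorname{dist}(a,\sigma(\hf))^{-1}\bigr)\|\Psi\|_\Sigma.
\]
All constants here come from Lemmas \ref{lWH} and \ref{lreg}, which are locally uniform on $\Par$.
\end{proof}

The identity $EE^*=1$ persists under continuation. So $\nu$ extends to a real-analytic function on $J$, and $\nu(t)\in\ZZ+\frac12$ implies $a(t)\in\sigma(\hf)$ there.

\subsection{The converse}\label{S4c}

\begin{prop}\label{pres}
Let $\psi$ be a normalized eigenfunction of $\hf$ and $\tf$, with eigenvalues $\lambda$ and $\tilde\lambda$. Then $t(\lambda)=\tilde t(\tilde\lambda)\in J$. At this point $\fc$ has a simple pole, with residue
\begin{equation}\label{eres}
2\pi i\,t'(\lambda)\,\tilde t'(\tilde\lambda)\,|f(x)\,G^\flat\psi(x)|^2\,\Gamma(x)/\tilde\Gamma(x)\in i\RR_{>0}
\end{equation}
for any real $x$ in any admissible strip.
\end{prop}
\begin{proof}
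Take $a=\lambda$, $\tilde a=\tilde\lambda$, $t=t(\lambda)$ and $\tilde t=\tilde t(\tilde\lambda)$. Admissible strips exist by \eqref{ejensen} and its dual; let $\Sigma$ be one. The function $\zeta=G^\flat\psi$ is nonzero by Theorem \ref{tsimple}, and $L^\flat\zeta=0$. Since $G^\flat$ commutes with $\tilde F$, also $\tilde G\tilde L\zeta=0$. By (N2) and (N1), $\tilde L\zeta=0$. So the quotient of $\zeta$ by $e^{i\tau x/\hbar}D_1h^\flat\tilde h$ is holomorphic and $i\hbar$-periodic on $\Sigma$, and is multiplied by $e^{\kappa(\tilde t-t)}$ under $x\mapsto x-2\pi i$. It is bounded and nonzero, so $t=\tilde t$, and it is constant. The same argument applies to $G^\flat\Psi$. We may therefore multiply $\Psi$ by a nonzero constant, which does not affect \eqref{ec}, to arrange that $G^\flat\Psi=\zeta$. By \eqref{ec}, $\fc$ then has at most a simple pole at $t$, with residue $-t'(\lambda)\langle g,\psi\rangle$.

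To compute this, fix a real $x_0\in\Sigma$. In $\int g\psi^*dx$, write $g=F\Psi^R$ to the right of $x_0$ and $g=F\Psi^L$ to its left. For each term $e_kV^k$ of $F$, move the shift onto $\psi$ by deforming the two half-lines. No poles are crossed, by \eqref{ecancel} and its counterpart for a bottom edge. The horizontal integrals cancel since $F\psi=0$. What remains is
\[
\langle g,\psi\rangle=\sum_k\int_{x_0}^{x_0+i\hbar k}(e_kV^k\Psi)\,\psi^*dx=\int_{x_0+i\RR}([\mathbf 1_+,F]\Psi)\,\psi^*dx,
\]
where $\mathbf 1_+$ is the indicator function of $\Im x>0$. Since $L\Psi=0$, we have $[\mathbf 1_+,F]\Psi=G[\mathbf 1_+,L]\Psi$. The function $[\mathbf 1_+,L]\Psi$ equals $-f\Psi$ for $0<\Im x<\hbar$ and vanishes elsewhere. As $G^\dagger=G^\flat$, we get
\begin{equation}\label{eflux}
\langle g,\psi\rangle=-\int_{x_0}^{x_0+i\hbar}\fj\,dx,\qquad\fj:=f\Psi\zeta^*.
\end{equation}
The equations $L\Psi=0$ and $L^\dagger\zeta=0$ show that $\fj$ is $i\hbar$-periodic.

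Write $(G^\flat)^{-1}=\sum_{k\geq0}e_kV^{-k}$. Then
\[
G^{-1}=\sum_{k\geq0}V^{-k}e_k^*,\qquad L^{-1}=\sum_{k\geq0}\frac{\Psi(x)}{(f\Psi)(x-i\hbar k)}V^k.
\]
Taking the term of degree zero in $F^{-1}=L^{-1}G^{-1}$ gives
\[
\fj\,\Gamma=\Psi(x)\sum_ke_k^*(x)\zeta^*(x-i\hbar k)=\Psi\cdot\bigl((G^\flat)^{-1}\zeta\bigr)^*=\Psi\Psi^*.
\]
So $\Psi\Psi^*/\Gamma$ is $i\hbar$-periodic. This computation used only the Floquet solution, and its dual shows that $\Psi\Psi^*/\tilde\Gamma$ is $2\pi i$-periodic. Hence $\Psi\Psi^*/\Gamma\tilde\Gamma$ has both periods and is a constant $K_0$, which is positive by Lemma \ref{lWH}(c). Thus $\fj=K_0\tilde\Gamma$. The mean of $\tilde\Gamma$ is $\kappa\tilde t'(\tilde\lambda)$, so \eqref{eflux} gives $\langle g,\psi\rangle=-2\pi iK_0\tilde t'(\tilde\lambda)$. On the real axis, $\fj\,\Gamma=|\Psi|^2$ yields $|\Psi|=|f\zeta|\Gamma$. So $K_0=|f\zeta|^2\Gamma/\tilde\Gamma$, which proves \eqref{eres}.
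\end{proof}

As $t$ and $\tilde t$ are increasing, the two operators order their common eigenfunctions in the same way. The points $t_n=t(\lambda_n)=\tilde t(\tilde\lambda_n)$ are exactly the points of $J$ where $\nu\in\ZZ+\frac12$. The residue of $\fc$ at $t_n$ is $i/(2\pi\nu'(t_n))$, so $\nu'(t_n)>0$. Consequently
\begin{equation}\label{en0}
\nu(t_n)=n+\tfrac12+n_0\qquad(n\geq0)
\end{equation}
for an integer $n_0$, which for now may depend on the parameters.

\section{Arbitrary Planck constants}\label{S5}

\subsection{Cancellation of poles}\label{S5a}

The terms $\Pi$ and $\tilde\Pi$ are not locally bounded in $\hbar$. Their sum is, because $\nu$ omits many values.

\begin{lem}\label{lbound}
Let $\hbar$ be Diophantine, let $N$ be the number of $t_n$ with $t_n\leq T+1$, and put $\delta=\min(1,\kappa)$. For $\Re t\geq T+2$,
\[
|\nu(t)-n_0|\leq C(N+1)|t|^M,\qquad|\nu(t)-\nu_0(t)|\leq C(N+1+\hbar^{-1})|t|^Me^{-\delta\Re t}.
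\]
Here $M$ is absolute, and $C$ depends only on bounds for $T$, $\delta^{-1}$ and the $|\log c_j|$.
\end{lem}
\begin{proof}
By \eqref{ereal} and \eqref{en0}, the function $u=\nu-n_0$ omits all negative half-integers on $\Re t>T$, and $|u(T+1)|\leq N+1$. Given $t$, choose a half-integer $\ell$ between $1+|u(t)|$ and $2+|u(t)|$. Then $-(u+\ell)/2\ell$ omits $0$ and $1$, and has modulus at most $1$ at $t$. Landau's theorem bounds its derivative at $t$ by $C/(\Re t-T)$. That is,
\[
|u'(t)|\leq C\,\frac{1+|u(t)|}{\Re t-T}
\]
with $C$ absolute. Integrating along the hyperbolic geodesic from $T+1$ bounds both $u$ and $u'$ by $C(N+1)|t|^M$, and we may assume $M\geq1$.

The function $e^{\delta t}t^{-M}(\nu-\nu_0)'$ is bounded on $\Re t\geq T+2$ by \eqref{enu}. On the boundary line it is $O(N+1+\hbar^{-1})$. By the Phragm\'en-Lindel\"of principle this bound holds throughout, and we integrate from $+\infty$.
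\end{proof}

Let Diophantine parameters converge to any point of $\Par$. By Lemmas \ref{lcont} and \ref{lbound}, the integers $N$ and $n_0$ stay bounded. Along a subsequence, $n_0$ is constant and $\nu$ converges locally uniformly on $\Re t>T+2$. The limit satisfies the bounds of Lemma \ref{lbound}, and it satisfies \eqref{en0} for large $n$. In particular $t_n\sim C\sqrt n$, and
\[
n_0=\lim_{n\to\infty}\bigl(\nu_0(t_n)-n-\tfrac12\bigr)
\]
is determined by the limiting operator. By \eqref{eBl}, so is the limiting function. Thus, for large $\Re t$, both $\nu$ and $n_0$ extend continuously to $\Par$. Since $\Par$ is connected, $n_0$ depends only on $\Delta$. We show in Appendix \ref{appA} that
\begin{equation}\label{ezero}
n_0=0.
\end{equation}

\subsection{Proof of the main theorem}\label{S5b}

\begin{proof}[Proof of Theorem \ref{tmain}]
Uniqueness is clear, and the Diophantine case is \eqref{en0} with \eqref{ezero}. Fix any point of $\Par$ and a sequence of Diophantine parameters converging to it, indicated by a superscript $(k)$. By Lemma \ref{lcont} and Theorem \ref{tsimple}, we can choose phases so that $\psi_n^{(k)}\to\psi_n$ in $L^2$, where $\psi_n$ is the $n$th eigenfunction of both limiting operators. Hence $t(\lambda_n)=\tilde t(\tilde\lambda_n)$, and this point $t_n$ lies in $J$ by \eqref{ejensen}. The $t_n$ are distinct.

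Let $I\subset J$ be a compact interval reaching beyond $T+3$, whose endpoints are not among the $t_n$. Put
\[
P^{(k)}(t)=\prod_{t_n\in I}(t-t_n^{(k)}),\qquad R^{(k)}=P^{(k)}\fc^{(k)}.
\]
By \eqref{ecbound}, the $R^{(k)}$ are holomorphic and uniformly bounded on a fixed neighborhood of $I$. By \S\ref{S5a} they converge on an open subset of it. By Vitali's theorem they converge locally uniformly to a function $R$.

We claim that $R$ has no zero on $I$. Since $|E^{(k)}|=1$ on $I$, we have $|R^{(k)}|\geq\frac12|P^{(k)}|$ there, so only the points $t_n$ are in question. Fix a strip $\Sigma$ admissible on $I$. By \eqref{ereg}, $\psi_n^{(k)}\to\psi_n$ locally uniformly on $\Sigma$. By Theorem \ref{tsimple}, applied at the limiting parameter, there is a real $x\in\Sigma$ with $G^\flat\psi_n(x)\neq0$. Lemma \ref{lWH} bounds the other factors in \eqref{eres} away from $0$ and $\infty$. So the residues of $\fc^{(k)}$ at $t_n^{(k)}$ stay away from zero, and $R(t_n)\neq0$.

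It follows that $E^{(k)}=P^{(k)}/R^{(k)}-1$ converges uniformly near $I$. The limit has modulus $1$ on $I$, and equals $-1$ exactly at the $t_n$. The functions $\nu^{(k)}$ already converge at the right end of $I$, so they converge uniformly on $I$ to a real-analytic function with the stated properties. This function continues the one found in \S\ref{S5a}, and so does not depend on the sequence. As Diophantine parameters are dense, joint continuity follows.
\end{proof}

\subsection{The maximally supersymmetric case}\label{S5c}

Now let $\hbar=2\pi$ and let $\vf$ be tempered. Boundary lattice points of $\Delta$ are primitive, so $\tf=\hf=-\vf(-e^{\hx},-e^{\hy})$. Our $t(a)$ is then the mirror map of \cite[\S3.1]{DKS}, and $J$ corresponds to $a>\vf_{\min}$.

We recall two facts from \cite[\S\S3.1--3.2]{DKS}; neither requires $\Delta\subset\RR\times[-1,1]$. First, the regulator class in $H^1(\C_a,\CC/4\pi^2\ZZ)$ takes the value
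\begin{equation}\label{eBei}
\int\log(-x_1)\,d\log x_2-\log(-x_2(P))\int d\log x_1
\end{equation}
on a loop in $\C_a\cap(\CC^*)^2$ based at $P$. The point $\nu^K(a)$ vanishes in the Jacobian when this class is represented by a holomorphic $1$-form. Second, $\C_a$ is smooth for $|a|>\vf_{\min}$, and by \cite[Lemma 3.1]{DKS} the normal function has a lift to the universal cover of $J(\C_a)=\CC/(\ZZ+\ZZ\Omega)$ with
\begin{equation}\label{eK}
\nu^K=\frac{r^\circ t^2}{8\pi^2}+\frac12+\frac{r^\circ}{12}+O(|t|e^{-\Re t})\qquad(\Re t\gg0).
\end{equation}
We continue this branch along the real axis.

\begin{thm}\label{tsusy}
For every reflexive $\Delta$ we have $\nu^K=\nu+\frac32$ on $J$, and \eqref{e1.1} holds.
\end{thm}
\begin{proof}
We first extend the construction of \cite[\S3.2]{DKS} to covers of any degree, by taking a trace. Choose coordinates in which no edge of $\Delta$ is horizontal. A change of coordinates in $\mathrm{SL}_2(\ZZ)$ affects neither the spectrum nor the symbol, since $\{x,-x\}=0$.

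Suppose that $\C_a$ is smooth and that a holomorphic form $\omega$ represents the regulator class. Pull $\C_a\cap(\CC^*)^2$ back along $x_1=-e^x$, and consider
\[
\chi=\exp\Bigl(\frac i{2\pi}\int(x\,d\log x_2-\omega)\Bigr).
\]
By \eqref{eBei}, continuation along a loop on which $x$ decreases by $2\pi ik$ multiplies $\chi$ by $(-x_2)^k$. So $\chi$ is single-valued on the pullback and satisfies $V\chi=-x_2\chi$. (If the pullback is disconnected, this rule defines $\chi$ on the remaining components.) Fix a holomorphic form $\omega_0\neq0$ on $\C_a$, and put
\[
\psi(x)=\sum\chi\,\frac{\omega_0}{dx},
\]
the sum being over the points above $x$. The cover of the $x$-plane is finite and $\psi\,dx$ is the trace of a holomorphic form, so $\psi$ is entire. The equation of the curve gives $\hf\psi=a\psi$ pointwise. The sheets carry distinct values of $x_2$, so $\psi\neq0$ by Vandermonde's determinant.

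At a puncture, $\log x_2$ is a real multiple of $x$ plus a holomorphic function. Hence $\chi$ is bounded for real $x$ and grows at most exponentially in horizontal strips, while $\omega_0/dx$ decays exponentially. So $\psi$ is a weak solution in $L^2$. By Lemmas \ref{lreg} and \ref{lD}, $a\in\sigma(\hf)$. This proves ``$\supseteq$'' in \eqref{e1.1}.

Next, $\nu_0=\frac{r^\circ t^2}{8\pi^2}-\frac r{12}$ and $r+r^\circ=12$. By \eqref{eK} and \S\ref{S5a}, the function $\nu^K-\nu-\frac32$ has polynomial growth on a half-plane and tends to $0$ along the real axis. By Rouch\'e's theorem, $\nu^K$ takes every large integer value near the real axis. We have just seen that these points give eigenvalues. So they are real, and $\nu^K-\nu-\frac32$ is an integer at each of them by Theorem \ref{tmain}. It therefore vanishes at all but finitely many of them, and so identically by \eqref{eBl}. Theorem \ref{tmain} now gives $\nu^K(\lambda_n)=n+2$ for all $n\geq0$, which proves ``$\subseteq$''.
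\end{proof}

In particular, the deduction of transcendence from the period conjecture in \cite[\S3.3]{DKS} now applies to every eigenvalue.

\appendix

\section{Some semiclassical calculations}\label{appA}

Here we prove \eqref{ezero} by counting eigenvalues in two ways. Since $n_0$ depends only on $\Delta$, we take $\vf$ tempered and let $\hbar\to0$ through Diophantine values. Fix a smooth nonincreasing function $\theta$, equal to $1$ on $(-\infty,0]$ and to $0$ on $[1,\infty)$. Put
\[
\Lambda=\log^2\hbar,\qquad\phi(\lambda)=\theta(\log\lambda-\Lambda),\qquad\langle u\rangle=-\int u(y)\theta'(y-\Lambda)\,dy.
\]
If $N(y)$ counts the eigenvalues up to $e^y$, then $\sum\phi(\lambda_n)=\langle N\rangle$.

By \eqref{ecs3}, a normalized eigenfunction with eigenvalue at most $e^y$ satisfies
\begin{equation}\label{etail}
\int_{|z|>\varrho}|\B\psi|^2\frac{dz}{2\pi\hbar}\leq Ce^{y-\ve\varrho}.
\end{equation}
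Since $\sum_n|\B\psi_n(z)|^2=1$, it follows that $N(y)\leq Cy^2/\hbar$ for $y\geq1$. Lemma \ref{lbound} now shows that $\nu(t(e^y))=\nu_0(y)+o(1)$ uniformly on $[\Lambda,\Lambda+1]$. By \eqref{en0}, $N(y)=\lfloor\nu(t(e^y))-n_0+\frac12\rfloor$. The derivative of $\nu_0$ on this interval is monotone and tends to infinity, so the fractional part averages to $\frac12$. Thus
\begin{equation}\label{ecount}
\textstyle\sum_n\phi(\lambda_n)=\langle\nu_0\rangle-n_0+o(1).
\end{equation}

For the second count, \eqref{etail} gives, for a large constant $C$,
\[
\sum_n\phi(\lambda_n)=\int_{|z|\leq C\Lambda}\langle\phi(\hf)\chi_z,\chi_z\rangle\frac{dz}{2\pi\hbar}+o(1).
\]
The distribution of $\xi=\hf/\vf[z]-1$ in the state $\chi_z$ is that of $\sum p_m(X^m-1)$ in the state $\chi_0$, where the weights $p_m=a_me^{m\cdot z}/\vf[z]$ sum to $1$. We have $\langle X^m\chi_0,\chi_0\rangle=e^{\hbar|m|^2/4}$, and after rescaling $x$ each $X^m-1$ is $O(\sqrt\hbar)$ on $\G$. So, uniformly in $z$, the first, second and fourth moments of $\xi$ are
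\[
\frac\hbar4\,\frac{\nabla^2\vf[z]}{\vf[z]}+O(\hbar^2),\qquad\frac\hbar2\,\frac{|\nabla\vf[z]|^2}{\vf[z]^2}+O(\hbar^2),\qquad O(\hbar^2).
\]
The functions $\lambda^k\phi^{(k)}(\lambda)$ are bounded independently of $\Lambda$. So the second-order Taylor expansion of $\phi(\vf[z](1+\xi))$ has remainder $O(|\xi|^3)$, and
\[
\langle\phi(\hf)\chi_z,\chi_z\rangle=\phi(\vf[z])+\tfrac\hbar4\nabla^2\bigl(\phi(\vf[z])\bigr)+O(\hbar^{3/2}).
\]
The Laplacian integrates to zero, and $\hbar^{1/2}\Lambda^2\to0$. Writing $\operatorname{vol}(y)$ for the area of $\{\vf[z]\leq e^y\}$, we obtain
\begin{equation}\label{eweyl}
\textstyle\sum_n\phi(\lambda_n)=\langle\operatorname{vol}\rangle/2\pi\hbar+o(1).
\end{equation}

This region lies in the polygon $\{v_j\cdot z\leq y\text{ for all }j\}$, whose area is $r^\circ y^2/2$. Consider the part of the boundary between the midpoints of the two sides meeting at the $j$th corner. In frame $j$, the polygon is bounded there by $z_2=y-\ell_j\max(z_1,0)$, and the region by $z_2=y-\ell_j\log(1+e^{z_1})+O(e^{-\ve y})$. As $\int_\RR\log(1+e^{-|x|})\,dx=\pi^2/6$, we find
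\[
\operatorname{vol}(y)=\frac{r^\circ y^2}2-\frac{r\pi^2}6+O(e^{-\ve y})=2\pi\hbar\,\nu_0(y)+O(\hbar^2+e^{-\ve y}).
\]
Comparing \eqref{ecount} with \eqref{eweyl} gives $n_0=0$.

\end{document}
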